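\documentclass[12pt, oneside]{amsart}
\usepackage{geometry}
\usepackage{amsmath, amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\Be}{\mathrm{B}}

\title{the sharp $k$-plane inequality and its reverse}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
We find the best constant in the reverse $L^p\to L^q$ inequality of Bennett and Tao for the $k$-plane transform on $\R^n$, for all $n$, $k$ and $0<q<1$. The same argument proves the conjecture of Baernstein and Loss on the forward inequality for $1<q\le 1+\frac n2$. When $k\le n-2$ we also prove that conjecture for every integer $q$, and for every $q$ if the function is radial. Its other cases are not settled here. At $q=0$ we obtain a sharp isoperimetric inequality for the shadows of arbitrary compact sets.
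\end{abstract}

\maketitle

\section{introduction}

\subsection{The Sharp $k$-Plane Inequality}

The $k$-plane transform records the integrals of a function on $\R^n$ over all affine $k$-planes. In this paper we compute its best $L^p\to L^q$ constant for every $0<q\le 1+\frac n2$. For $q<1$ the inequality is a lower bound, and our answer covers the whole range. For $q>1$ it confirms a large part of a conjecture of Baernstein and Loss.

The proof follows the scheme that Zhang \cite{Zha} introduced for the endpoint multilinear $k_j$-plane theorem. One auxiliary object is intersected with itself $n$ times in space and $k$ times on each $k$-plane. His object is a polynomial. Ours is a convex function, and with this change no step loses a constant.

Fix $1\le k\le n-1$. Let $\mathrm{d}V$ be the invariant probability measure on the Grassmannian $\Gr(n,k)$, and let $P_V$ be the orthogonal projection onto $V$. For a Borel function $f\ge 0$ on $\R^n$ put
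\[
T_Vf(y)=\int_V f(y+v)\dd v\quad (y\in V^\perp),\qquad
\|Tf\|_q^q=\int_{\Gr(n,k)}\|T_Vf\|_{L^q(V^\perp)}^q\dd V .
\]
Dilations show that $\|Tf\|_q$ can be compared with $\|f\|_p$ only when
\begin{equation}\label{scaling}
\frac qp=1+\frac{k(q-1)}{n},
\end{equation}
and $p$ will always be defined by (\ref{scaling}). For $q\ge0$, $q\ne1$, let
\[
\alpha=\frac{n}{2(q-1)},\qquad \epsilon=\operatorname{sgn}\alpha ,
\]
and for $1\le j\le n$ let
\[
\omega_j=\pi^{j/2}\frac{\Gamma(\alpha)}{\Gamma(\alpha+\frac j2)}\quad\text{if } q>1,\qquad
\omega_j=\pi^{j/2}\frac{\Gamma(1-\alpha-\frac j2)}{\Gamma(1-\alpha)}\quad\text{if } q<1 .
\]
Note that $\alpha\le-\frac n2$ when $q<1$. Finally, for $q>0$ set
\[
C_q=\big(\omega_k\,\omega_n^{-k/n}\big)^{\frac{q-1}{q}},\qquad
f_q(x)=(1+\epsilon|x|^2)_+^{-\alpha-\frac k2}.
\]
We check in Lemma \ref{extremal} that $\|Tf_q\|_q=C_q\|f_q\|_p$.

By the work of Oberlin and Stein \cite{OS}, Drury \cite{Dru} and Christ \cite{Chr84}, $T$ is bounded from $L^p$ to $L^q$ for $1\le q\le n+1$. In 1997 Baernstein and Loss conjectured that $f_q$ is an extremizer.

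\begin{conj}[Baernstein-Loss \cite{BL}]\label{BLconj}
If $1<q\le n+1$, then for all $f\ge0$,
\begin{equation}\label{forward}
\|Tf\|_q\le C_q\|f\|_p .
\end{equation}
\end{conj}

They proved it for $q=2$, where it is a case of Lieb's sharp Hardy-Littlewood-Sobolev inequality \cite{Lie}. They also proved it for $k=2$ and integer $q$, where symmetrization reduces it to an inequality of Bliss. The endpoint $q=n+1$ was settled by Christ \cite{Chr14} for $k=n-1$ and by Drouot \cite{Dro} in general, and Flock \cite{Flo} found all extremizers there. These arguments rely on rearrangement and expand the $q$-th power as a multiple integral. To our knowledge the conjecture was not known for any non-integer $q$.

\begin{thm}[Sharp $k$-Plane Theorem]\label{forwardthm}
Inequality (\ref{forward}) holds, with equality for $f=f_q$, in each of the following cases:

(1) $1<q\le 1+\frac n2$, with $k$ and $f$ arbitrary;

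(2) $k\le n-2$ and $f$ is radial, with $1<q<\infty$ arbitrary;

(3) $k\le n-2$ and $q$ is an integer with $2\le q\le n+1$, with $f$ arbitrary.
\end{thm}

This falls short of the whole conjecture. We do not treat general $f$ when $q\in(1+\frac n2,n+1)$ is not an integer, and we prove nothing in that interval when $k=n-1$.

\subsection{The Sharp Reverse Inequality}

For $0<q<1$ we have $q<p<1$, and the inequality changes direction. This was discovered by Bennett and Tao as an application of their adjoint Brascamp-Lieb inequalities.

\begin{thm}[Bennett-Tao \cite{BT}]
If $0<q<1$, then $\|Tf\|_q\ge\|f\|_p$ for all $f\ge0$.
\end{thm}

They observed that the constant $1$ is not optimal, and left the optimal constant undetermined. We determine it in all cases.

\begin{thm}[Sharp Reverse $k$-Plane Theorem]\label{reversethm}
If $0<q<1$, then for all $f\ge0$,
\begin{equation}\label{reverse}
\|Tf\|_q\ge C_q\|f\|_p ,
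\end{equation}
and equality holds for $f=f_q$.
\end{thm}

For instance, the X-ray transform in the plane satisfies $\|Tf\|_{1/2}\ge\frac{8}{3\sqrt{2\pi}}\|f\|_{2/3}$, with equality for $(1-|x|^2)_+^{3/2}$.

Theorem \ref{forwardthm}(1) and Theorem \ref{reversethm} both follow from a stronger statement with a mixed norm, and this is the one we prove.

\begin{thm}[Mixed Norm Version]\label{mixedthm}
Let $0<q\le 1+\frac n2$, $q\ne1$. If $f\ge0$ and $0<\|f\|_p<\infty$, then
\begin{equation}\label{mixed}
\int_{\Gr(n,k)}\left(\frac{\|T_Vf\|_q}{C_q\|f\|_p}\right)^{\alpha q}\dd V\le1 ,
\end{equation}
with equality for $f=f_q$.
\end{thm}

For $k=1$ and $q=2$ a stronger inequality, with twice the exponent, is due to Haddad and Ludwig \cite{HL}.

\subsection{Shadows of Arbitrary Sets}

As $q\to0$, the quantity $\|T_Vf\|_q^q$ tends to the measure of the support of $T_Vf$. So the case $q=0$ is a statement about projections. Milman and Yehudayoff \cite{MY} proved Lutwak's conjecture that among convex bodies $K$ of given volume, ellipsoids maximize $\int_{\Gr(n,m)}|P_WK|^{-n}\dd W$. Their proof uses convexity, and they raise the question of general compact sets. We obtain half of their exponent with no assumption on the set.

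\begin{thm}[Shadow Theorem]\label{shadowthm}
Let $1\le m\le n-1$. Let $E\subseteq\R^n$ be a compact set of positive volume and let $B_E$ be a ball of the same volume. Then
\begin{equation}\label{shadow}
\int_{\Gr(n,m)}|P_WE|^{-\frac n2}\dd W\le\int_{\Gr(n,m)}|P_WB_E|^{-\frac n2}\dd W .
\end{equation}
\end{thm}

By Jensen's inequality, balls therefore minimize the geometric mean of $|P_WE|$. This extends the sharp averaged Loomis-Whitney inequality of \cite{MY} from convex bodies to compact sets. Balls also minimize the arithmetic mean, whose study for non-convex sets goes back to Ohmann \cite{Ohm}.

\subsection{Idea of the Proofs}

Zhang's argument has three parts. First, Guth's visibility lemma \cite{Gut} and a wedge product estimate give a polynomial whose zero set has large $n$-fold self-intersection wherever one wishes. Second, B\'ezout's theorem bounds the $k$-fold self-intersection of the same zero set on every $k$-plane. Third, an inequality of linear algebra compares the two at each point. Gressman \cite{Gre1,Gre2} showed that Zhang's theorem yields $L^p$-improving estimates for Radon-like transforms. Each of the three parts loses a constant depending on the dimension.

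To avoid these losses we think of the polynomial as tropical. A tropical polynomial is a piecewise linear convex function $\phi$. Up to normalization, the $n$-fold self-intersection of its corner locus is the Monge-Amp\`ere measure of $\phi$, and B\'ezout's theorem says that the total mass is the volume of the gradient image; see \cite{PR}. This is only motivation, but it tells us what to do with a general convex $\phi$. The self-intersection in space should be $\det D^2\phi$, and Brenier's theorem prescribes it exactly. The self-intersection on a plane parallel to $V$ should be $\det(D^2\phi|_V)$, and it is bounded because $P_V\nabla\phi$ is injective on that plane. The linear algebra becomes an exact identity on the Grassmannian.

One more ingredient is needed for sharpness. On every plane, the self-intersection has to be proportional to $f_q$ when $f=f_q$. We arrange this by counting intersections with the weight $(1-\epsilon|P_V\nabla\phi|^2)^{\alpha-1}$. The weight turns out to be a power of $\det(B|_V)$ for a second matrix $B$, so the same identity handles it.

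Brenier maps have been used to find sharp constants before, notably by Barthe \cite{Bar} and by Cordero-Erausquin, Nazaret and Villani \cite{CNV}. Serre \cite{Ser} used them to prove an inequality for divergence-free tensors that is closely related to the multilinear Kakeya inequality. What we add is the weighted count on each $k$-plane and its combination with the average over the Grassmannian.

\subsection{Outline of the Paper}

In Section 2 we choose the convex function. Section 3 contains the linear algebra and Section 4 the intersection estimate. We prove Theorems \ref{mixedthm}, \ref{reversethm}, \ref{shadowthm} and \ref{forwardthm}(1) in Section 5. Section 6 gives a one-dimensional analogue of the argument, which we use in Section 7 to finish the proof of Theorem \ref{forwardthm}.

\section{Convex Function with Prescribed Self-Intersection}

\begin{defn}
In any dimension, let $w(\xi)=(1-\epsilon|\xi|^2)^{\alpha-1}$ when $1-\epsilon|\xi|^2>0$, and $w(\xi)=0$ otherwise. The \emph{target density} on $\R^n$ is $\rho=w/\omega_n$.
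\end{defn}

We use the beta integrals
\begin{equation}\label{beta}
\int_{\R^j}(1-|v|^2)_+^{s-1}\dd v=\frac{\pi^{j/2}\Gamma(s)}{\Gamma(s+\frac j2)},\qquad
\int_{\R^j}(1+|v|^2)^{-s-\frac j2}\dd v=\frac{\pi^{j/2}\Gamma(s)}{\Gamma(s+\frac j2)},
\end{equation}
valid for $s>0$. They give $\int_{\R^j}w=\omega_j$, so $\rho$ is a probability density.

The following theorem takes the place of the visibility lemma. Existence is due to Brenier \cite{Bre}, and to McCann \cite{McC95} in the absence of moment conditions. Part (a) is Alexandrov's theorem, see \cite[Theorem 14.25]{Vil}. Part (b) is \cite[Theorem 4.4]{McC97}.

\begin{thm}[Brenier, McCann]\label{brenier}
Let $F$ be a Borel probability density on $\R^n$. There are a convex function $\phi:\R^n\to(-\infty,\infty]$ and a Borel set $X\subseteq\{0<F<\infty\}$, contained in the interior of $\{\phi<\infty\}$ and with $\int_XF=1$, such that the following hold.

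(a) At each $x\in X$ the gradient $\xi(x)=\nabla\phi(x)$ exists, and there is a symmetric matrix $A(x)\ge0$ with
\begin{align*}
\phi(x+h)&=\phi(x)+\xi(x)\cdot h+\tfrac12A(x)h\cdot h+o(|h|^2),\\
\xi(x+h)&=\xi(x)+A(x)h+o(|h|)\qquad(x+h\in X).
\end{align*}

(b) $w(\xi(x))\det A(x)=\omega_nF(x)$ for each $x\in X$.

(c) The map $\xi$ pushes $F\dd x$ forward to $\rho\dd\xi$.
\end{thm}

By (b), at every point of $X$ the matrix $A$ is positive definite and $w(\xi)>0$. We will not need any further regularity of $\phi$.

The example to keep in mind is $F=f_q^p/\omega_n$. Then $\phi=\epsilon\sqrt{1+\epsilon|x|^2}$, and $A$ is a scalar multiple of $I-\epsilon\,\xi\otimes\xi$. We record the norms of $f_q$ now.

\begin{lem}\label{extremal}
For every $q>0$, $q\ne1$, and every $V\in\Gr(n,k)$, we have $\|T_Vf_q\|_q=C_q\|f_q\|_p$.
\end{lem}

\begin{proof}
By (\ref{scaling}), $p(\alpha+\frac k2)=\alpha q=\alpha+\frac n2$. So (\ref{beta}) gives $\|f_q\|_p^p=\omega_n$. After rescaling $v$, it also gives $T_Vf_q(y)=\omega_k(1+\epsilon|y|^2)_+^{-\alpha}$. One more use of (\ref{beta}) yields
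\[
\|T_Vf_q\|_q^q=\omega_k^q\int_{\R^{n-k}}(1+\epsilon|y|^2)_+^{-\alpha-\frac n2}\dd y=\omega_k^{q-1}\omega_n .
\]
Hence $\|T_Vf_q\|_q^q/\|f_q\|_p^q=\omega_k^{q-1}\omega_n^{1-q/p}=C_q^q$.
\end{proof}

\section{Linear Algebra Preliminaries}

For a positive definite matrix $A$, let $A|_V$ be the operator $P_VA$ on $V$.

\begin{defn}
$J_A(V)=(\det A)^{\frac k2}\det(A|_V)^{-\frac n2}$.
\end{defn}

The next identity is classical. It expresses the affine invariance of the dual affine quermassintegrals \cite{Gri} in the case of ellipsoids.

\begin{lem}\label{grass}
For every positive definite $A$, $\int_{\Gr(n,k)}J_A(V)\dd V=1$.
\end{lem}

\begin{proof}
The linear Blaschke-Petkantschin formula \cite[Theorem 7.2.1]{SW} states that for Borel $\Phi\ge0$,
\[
\int_{(\R^n)^k}\Phi=c_{n,k}\int_{\Gr(n,k)}\int_{V^k}\Phi(v_1,\ldots,v_k)\,|v_1\wedge\cdots\wedge v_k|^{n-k}\dd v_1\cdots\mathrm{d}v_k\dd V .
\]
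Take $\Phi=\exp(-\pi\sum_iAv_i\cdot v_i)$. The left hand side is $(\det A)^{-k/2}$. In the inner integral substitute $v_i=(A|_V)^{-1/2}u_i$. The Jacobian is $\det(A|_V)^{-k/2}$ and the wedge product contributes $\det(A|_V)^{-(n-k)/2}$. So $\int J_A\dd V$ does not depend on $A$, and for $A=I$ it is $1$.
\end{proof}

For $\xi\in\R^n$ with $w(\xi)>0$, let $B_\xi=I-\epsilon\,\xi\otimes\xi$. This matrix is positive definite, and
\begin{equation}\label{weightdet}
w(\xi)=(\det B_\xi)^{\alpha-1},\qquad w(P_V\xi)=\det(B_\xi|_V)^{\alpha-1}.
\end{equation}
We write $J_\xi$ for $J_{B_\xi}$.

\begin{lem}\label{marginal}
For every $V\in\Gr(n,k)$, $\int J_\xi(V)\rho(\xi)\dd\xi=1$.
\end{lem}

\begin{proof}
Since $\rho$ is radial, the integral does not depend on $V$. Its average over $V$ is $1$ by Lemma \ref{grass}.
\end{proof}

The last lemma compares the weighted self-intersection on $V$ with the one in space.

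\begin{lem}\label{pointwise}
If $A$ is positive definite and $w(\xi)>0$, then
\[
\big(w(P_V\xi)\det(A|_V)\big)^{1-q}=\big(w(\xi)\det A\big)^{\frac{k(1-q)}{n}}\left(\frac{J_A(V)}{J_\xi(V)}\right)^{\frac1\alpha}J_\xi(V).
\]
\end{lem}

\begin{proof}
For any positive definite $B$ we have $\det(B|_V)=(\det B)^{k/n}J_B(V)^{-2/n}$. Apply this to $A$ and to $B_\xi$. By (\ref{weightdet}),
\[
w(P_V\xi)\det(A|_V)=\big(w(\xi)\det A\big)^{\frac kn}J_A(V)^{-\frac2n}J_\xi(V)^{-\frac{2(\alpha-1)}{n}} .
\]
Now raise this to the power $1-q$ and use $\frac{2(q-1)}{n}=\frac1\alpha$.
\end{proof}

\section{Integral Geometry Preliminaries}

The following is our version of Zhang's intersection estimate. Its constant is $1$.

\begin{thm}[Intersection Estimate]\label{intersection}
Let $\phi$, $X$, $\xi$, $A$ be as in Theorem \ref{brenier}. For every $V\in\Gr(n,k)$, every $y\in V^\perp$ and every Borel function $u\ge0$ on $V$,
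\begin{equation}\label{bezout}
\int_{X\cap(y+V)}u(P_V\xi(x))\det(A(x)|_V)\dd\mathcal{H}^k(x)\le\int_Vu .
\end{equation}
\end{thm}

When $k=1$ and $u$ is the characteristic function of an interval, this is the familiar bound for the integral of the second derivative of a convex function by the increase of its slope. It plays the role of Guth's cylinder estimate.

\begin{proof}
Let $Y=X\cap(y+V)$ and let $\eta=P_V\xi:Y\to V$.

We first show that $\eta$ is injective. Suppose that $x$ and $x+h$ are distinct points of $Y$ with the same image. Since $h\in V$, the convex function $t\mapsto\phi(x+th)$ has the same derivative at $t=0$ and at $t=1$. So it is affine on $[0,1]$. This contradicts Theorem \ref{brenier}(a), because $A(x)h\cdot h>0$.

By Theorem \ref{brenier}(a) again, $\eta$ is differentiable relative to $Y$ at every point of $Y$, with derivative $A(x)|_V$. Hence $Y$ is a countable disjoint union of Borel sets on each of which $\eta$ is Lipschitz. A Lipschitz extension from such a set has derivative $A(x)|_V$ at almost every point of the set. The area formula \cite[3.2.5]{Fed} and injectivity now show that the left hand side of (\ref{bezout}) equals $\int_{\eta(Y)}u$.
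\end{proof}

\section{Proof of Theorem \ref{mixedthm} and Theorem \ref{shadowthm}}

We collect the previous three sections in one proposition, which includes the case $q=0$. The function $g$ below is the weighted self-intersection on the plane through $x$ parallel to $V$.

\begin{prop}\label{key}
Let $0\le q\le1+\frac n2$, $q\ne1$, and let $F$ be a Borel probability density on $\R^n$. There are a Borel set $X\subseteq\{F>0\}$ with $\int_XF=1$, a Borel function $g:X\times\Gr(n,k)\to(0,\infty)$ and a probability density $\Theta$ on $\Gr(n,k)$ such that for every $V$,
\begin{equation}\label{key1}
\int_{X\cap(y+V)}g(x,V)\dd\mathcal{H}^k(x)\le\omega_k\qquad\text{for all }y\in V^\perp,
\end{equation}
and
\begin{equation}\label{key2}
\left(\omega_n^{\frac{k(q-1)}n}\int_XF(x)^{1+\frac{k(q-1)}n}g(x,V)^{1-q}\dd x\right)^{\alpha}\le\Theta(V).
\end{equation}
\end{prop}

\begin{proof}
Apply Theorem \ref{brenier} to $F$ and put
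\[
g(x,V)=w(P_V\xi(x))\det(A(x)|_V),\qquad \Theta(V)=\int_XJ_{A(x)}(V)F(x)\dd x .
\]
Then (\ref{key1}) is Theorem \ref{intersection} with $u=w$. By Lemma \ref{grass} and Tonelli's theorem, $\int\Theta\dd V=1$.

Fix $V$ and define on $X$
\[
R(x)=\frac{J_{A(x)}(V)}{J_{\xi(x)}(V)},\qquad \mathrm{d}\nu(x)=J_{\xi(x)}(V)F(x)\dd x .
\]
By Theorem \ref{brenier}(c) and Lemma \ref{marginal}, $\nu$ is a probability measure. By Lemma \ref{pointwise} and Theorem \ref{brenier}(b), the quantity in parentheses in (\ref{key2}) equals $\int R^{1/\alpha}\dd\nu$. Our assumption on $q$ says that $\frac1\alpha\le1$. So the inequality between power means gives
\begin{equation}\label{powermean}
\left(\int R^{\frac1\alpha}\dd\nu\right)^\alpha\le\int R\dd\nu=\Theta(V),
\end{equation}
whatever the sign of $\alpha$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mixedthm}]
Normalize $\|f\|_p=1$ and apply Proposition \ref{key} to $F=f^p$. By (\ref{scaling}), the power of $F$ in (\ref{key2}) is $f^q$. Fix $V$ and write $Y_y=X\cap(y+V)$. Since $f=0$ almost everywhere outside $X$, we have $T_Vf(y)=\int_{Y_y}f$ for almost every $y$.

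Suppose $q>1$. H\"older's inequality and (\ref{key1}) give
\[
\Big(\int_{Y_y}f\Big)^q\le\Big(\int_{Y_y}g\Big)^{q-1}\int_{Y_y}f^qg^{1-q}\le\omega_k^{q-1}\int_{Y_y}f^qg^{1-q}.
\]
Integrating in $y$, we obtain
\begin{equation}\label{onedirection}
\left(\frac{\|T_Vf\|_q}{C_q}\right)^q\le\omega_n^{\frac{k(q-1)}n}\int_Xf^qg^{1-q}\dd x .
\end{equation}

Suppose $q<1$. Now H\"older's inequality and (\ref{key1}) give
\[
\int_{Y_y}f^qg^{1-q}\le\Big(\int_{Y_y}f\Big)^q\omega_k^{1-q},
\]
so (\ref{onedirection}) holds with the inequality reversed.

We have $\alpha>0$ in the first case and $\alpha<0$ in the second. In both cases, raising to the power $\alpha$ and using (\ref{key2}) yields
\[
\left(\frac{\|T_Vf\|_q}{C_q}\right)^{\alpha q}\le\Theta(V).
\]
Integration over $V$ proves (\ref{mixed}). Equality for $f_q$ is Lemma \ref{extremal}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{forwardthm}(1) and Theorem \ref{reversethm}]
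By monotone convergence we may assume $0<\|f\|_p<\infty$. Let $h(V)=\|T_Vf\|_q^q/(C_q\|f\|_p)^q$. The function $t\mapsto t^\alpha$ is convex both for $\alpha\ge1$ and for $\alpha<0$. So Jensen's inequality and (\ref{mixed}) give
\[
\Big(\int h\dd V\Big)^\alpha\le\int h^\alpha\dd V\le1 .
\]
If $\alpha\ge1$ this says $\int h\le1$, which is (\ref{forward}). If $\alpha<0$ it says $\int h\ge1$, which is (\ref{reverse}).
\end{proof}

\begin{proof}[Proof of Theorem \ref{shadowthm}]
By dilation we may assume $|E|=1$. Apply Proposition \ref{key} with $k=n-m$, $q=0$ and $F=\chi_E$, so that $\alpha=-\frac n2$ and $X\subseteq E$. The plane $y+V$ misses $X$ unless $y\in P_{V^\perp}E$. Hence (\ref{key1}) gives
\[
\int_Xg(x,V)\dd x\le\omega_k\,|P_{V^\perp}E| .
\]
Combining this with (\ref{key2}),
\begin{equation}\label{shadowpt}
\big(\omega_k\,\omega_n^{-k/n}\,|P_{V^\perp}E|\big)^{-\frac n2}\le\Theta(V).
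\end{equation}
Let $\kappa_j=\pi^{j/2}/\Gamma(1+\frac j2)$ be the volume of the unit ball of $\R^j$. For $\alpha=-\frac n2$ we have $\omega_j=\kappa_n/\kappa_{n-j}$. Therefore
\[
\big(\omega_k\,\omega_n^{-k/n}\big)^{-1}=\kappa_m\,\kappa_n^{-m/n}=|P_{V^\perp}B_E| .
\]
Integrating (\ref{shadowpt}) over $V$ proves (\ref{shadow}).
\end{proof}

The restriction $q\le1+\frac n2$ was used only to have $\frac1\alpha\le1$ in (\ref{powermean}) and in the final application of Jensen's inequality. For larger $q$ those steps go the wrong way. In the rest of the paper we get around this for radial functions, using a symmetry that is special to that case.

\section{An analogue of Proposition \ref{key}}

On radial functions $T$ is a fractional integral. The symmetry we need changes the dimension to a value that may not be an integer, so we repeat the argument in one variable with real parameters. We write $\Be$ for the beta function.

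Let $a,b,c>0$ and $S=a+b+c$. In this section
\[
p=\frac{S}{a+b},\qquad q=\frac Sa,\qquad q'=\frac{S}{b+c}.
\]
For $F\ge0$ on $(0,\infty)$ put $I_bF(\sigma)=\int_\sigma^\infty F(t)(t-\sigma)^{b-1}\dd t$, and consider the ratio
\[
\mathcal{R}_{a,b,c}(F)=\frac{\|I_bF\|_{L^q(\sigma^{c-1}\mathrm{d}\sigma)}}{\|F\|_{L^p(t^{b+c-1}\mathrm{d}t)}} .
\]

The analogue of Lemma \ref{grass} is the identity
\begin{equation}\label{betagrass}
\int_0^1\frac{(1-y)^{b-1}y^{c-1}}{(\lambda(1-y)+y)^{b+c}}\dd y=\Be(b,c)\,\lambda^{-b}\qquad(\lambda>0),
\end{equation}
which follows from the substitution $z=y/(\lambda(1-y)+y)$.

\begin{lem}\label{oneD}
If $a\ge1$, then $\mathcal{R}_{a,b,c}$ is maximized by $F_0(t)=(1+t)^{-a-b}$.
\end{lem}

\begin{proof}
By density and Fatou's lemma we may assume that $F$ is positive and continuous. Normalize $\int F^pt^{b+c-1}\dd t=1$. Let $\tau:(0,\infty)\to(0,1)$ be the increasing $C^1$ bijection with
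\begin{equation}\label{oneDMA}
\tau^{b+c-1}(1-\tau)^{a-1}\tau'=\Be(b+c,a)\,F^p\,t^{b+c-1}.
\end{equation}
For fixed $\sigma>0$, the function $\eta(t)=\tau(t)(1-\sigma/t)$ increases from $0$ to $1$ on $(\sigma,\infty)$. Define
\[
g(t,\sigma)=\frac{\eta^{b-1}(1-\eta)^{a-1}\eta'}{(t-\sigma)^{b-1}},\qquad\text{so that}\qquad
\int_\sigma^\infty g\,(t-\sigma)^{b-1}\dd t=\Be(b,a).
\]
By H\"older's inequality,
\begin{equation}\label{holder1}
I_bF(\sigma)^q\le\Be(b,a)^{q-1}\int_\sigma^\infty F^qg^{1-q}(t-\sigma)^{b-1}\dd t .
\end{equation}
Integrating against $\sigma^{c-1}\mathrm{d}\sigma$ and substituting $\sigma=ty$, we get
\begin{equation}\label{afterholder}
\mathcal{R}_{a,b,c}(F)^q\le\Be(b,a)^{q-1}\int_0^\infty F^qt^{b+c-1}\int_0^1g^{1-q}(1-y)^{b-1}y^{c-1}\dd y\dd t .
\end{equation}

Write $\lambda=t\tau'/\tau$. Then $\eta'=\frac\tau t(\lambda(1-y)+y)$ and $1-\eta=(1-\tau)(1-y)+y$, so
\[
g=\Big(\frac\tau t\Big)^b\big(\lambda(1-y)+y\big)\big((1-\tau)(1-y)+y\big)^{a-1}.
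\]
We have $q-1=(b+c)/a$. Since $a\ge1$, we may apply H\"older's inequality in $y$ with weights $\frac1a$ and $1-\frac1a$. Together with (\ref{betagrass}) and then (\ref{oneDMA}), this gives
\begin{align}
\int_0^1g^{1-q}(1-y)^{b-1}y^{c-1}\dd y
&\le\Be(b,c)\left(\Big(\frac\tau t\Big)^{b+c}\lambda\,(1-\tau)^{a-1}\right)^{-\frac ba}\label{holder2}\\
&=\Be(b,c)\big(\Be(b+c,a)F^p\big)^{-\frac ba}.\nonumber
\end{align}
Since $q-pb/a=p$, we conclude from (\ref{afterholder}) that
\[
\mathcal{R}_{a,b,c}(F)^q\le\Be(b,a)^{q-1}\,\Be(b,c)\,\Be(b+c,a)^{-\frac ba}.
\]

If $F$ is the normalized multiple of $F_0$, then $\tau=t/(1+t)$, $\lambda=1-\tau$ and $g=(1+\sigma)^a(1+t)^{-a-b}$. So (\ref{holder1}) and (\ref{holder2}) are both equalities.
\end{proof}

The dual form of Lemma \ref{oneD} covers a different set of parameters.

\begin{lem}\label{oneDdual}
If $c\ge1$, then $\mathcal{R}_{a,b,c}$ is maximized by $F_0$ for every $a>0$.
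\end{lem}

\begin{proof}
By duality, $\sup\mathcal{R}_{a,b,c}$ is the norm of the bilinear form
\[
\Lambda_{a,b,c}(F,H)=\iint_{0<\sigma<t}F(t)H(\sigma)(t-\sigma)^{b-1}\sigma^{c-1}\dd\sigma\dd t
\]
on $L^p(t^{b+c-1}\mathrm{d}t)\times L^{q'}(\sigma^{c-1}\mathrm{d}\sigma)$. Put
\[
\tilde F(t)=t^{-b-c}H(1/t),\qquad \tilde H(\sigma)=\sigma^{-a-b}F(1/\sigma).
\]
The change of variables $(\sigma,t)\mapsto(1/t,1/\sigma)$ shows that $\Lambda_{a,b,c}(F,H)=\Lambda_{c,b,a}(\tilde F,\tilde H)$. Also
\[
\int\tilde F^{q'}t^{a+b-1}\dd t=\int H^{q'}\sigma^{c-1}\dd\sigma,\qquad
\int\tilde H^p\sigma^{a-1}\dd\sigma=\int F^pt^{b+c-1}\dd t .
\]
The left hand sides define exactly the norms attached to the triple $(c,b,a)$. So the two forms have the same norm, and their extremal pairs correspond.

By Lemma \ref{oneD}, the norm of $\Lambda_{c,b,a}$ is attained at $\tilde F=(1+t)^{-b-c}$ and $\tilde H=(I_b\tilde F)^{(a+b)/c}$. Since $I_b\tilde F=\Be(b,c)(1+\sigma)^{-c}$, the function $\tilde H$ is a multiple of $(1+\sigma)^{-a-b}$. The corresponding $F(t)=t^{-a-b}\tilde H(1/t)$ is a multiple of $F_0$.
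\end{proof}

\section{Proof of Theorem \ref{forwardthm}}

Part (1) was proved in Section 5.

\begin{proof}[Proof of part (2)]
Take $a=\alpha$, $b=\frac k2$ and $c=\frac{n-k}2$. Then the exponents $p$ and $q$ of Section 6 agree with those of (\ref{scaling}). Let $f(x)=F(|x|^2)$. In polar coordinates, $T_Vf(y)$ is a constant multiple of $I_bF(|y|^2)$, and $\|Tf\|_q/\|f\|_p$ is a constant multiple of $\mathcal{R}_{a,b,c}(F)$. The constants do not depend on $F$.

Since $k\le n-2$, we have $c\ge1$. By Lemma \ref{oneDdual} the ratio is largest when $F=F_0$, that is, when $f=f_q$. By Lemma \ref{extremal} its value there is $C_q$.
\end{proof}

\begin{proof}[Proof of part (3)]
Let $f^*$ be the symmetric decreasing rearrangement of $f$. We use the known rearrangement inequality for the $k$-plane transform \cite{Chr84,BL}: if $q$ is an integer with $1\le q\le n+1$, then $\|Tf\|_q\le\|Tf^*\|_q$. Part (2) now gives
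\[
\|Tf\|_q\le\|Tf^*\|_q\le C_q\|f^*\|_p=C_q\|f\|_p . \qedhere
\]
\end{proof}

\end{document}
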